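# A sharp dimension-free Jackson–Bernstein theorem for strongly log-concave measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu=e^{-V}dx$ be a log-concave probability measure on $\mathbb R^d$, and let $f_k$ be the degree-$k$ component of $f$ in the orthogonal polynomials of $\mu$. We prove that $\int|\nabla f|^2d\mu\ge\kappa\sum_k k\|f_k\|^2$ if $\nabla^2V\ge\kappa I$, and that $\int|\nabla f|^2d\mu\le\beta\sum_k k\|f_k\|^2$ if $\nabla^2V\le\beta I$. Thus every strongly log-concave measure has the Gaussian rate of polynomial approximation, with the Gaussian constant. We also obtain optimal dimension-free rates for faster-growing potentials and convex bodies, and extend the Gaussian surface area bounds of learning theory.

## 1. Introduction

Throughout, $\mu=e^{-V}dx$ is a probability measure with $V:\mathbb R^d\to\mathbb R\cup\{+\infty\}$ convex. We call $\mu$ *$\kappa$-log-concave* if $V-\kappa|x|^2/2$ is convex, and *strongly log-concave* if this holds for some $\kappa>0$. Unlabelled norms are those of $L^2(\mu)$, and $C$ denotes absolute constants.

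Let $\mathcal P_m$ be the polynomials of total degree at most $m$. Polynomials are dense in $L^2(\mu)$, so each $f\in L^2(\mu)$ has an orthogonal expansion $f=\sum_k f_k$ with $f_k\in\mathcal P_k\ominus\mathcal P_{k-1}$. Put
$$E_m(f)=\inf_{P\in\mathcal P_m}\|f-P\|,\qquad\text{so that}\qquad \sum_{m\ge0}E_m(f)^2=\sum_k k\|f_k\|^2 .$$

For the standard Gaussian, the Hermite expansion gives $\|\nabla f\|^2=\sum_k k\|f_k\|^2$. Hence $E_m(f)^2\le\|\nabla f\|^2/(m+1)$ in every dimension. We settle the following problem.

> Does a dimension-free bound of this kind hold for all strongly log-concave measures, without product structure or an explicit orthogonal basis?

### Previous results

- **Degree zero.** The case $m=0$ is the Brascamp–Lieb inequality [BL]. The recent proofs of the Kannan–Lovász–Simonovits conjecture [BKL, BaK], and the work of Song and Zhang described there, extend this case to all isotropic log-concave measures.
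- **Dimension one.** For weights $e^{-|x|^q}$ with $q>1$, the optimal rate is $m^{-(1-1/q)}$, by work of Freud and of Levin and Lubinsky (see [Lu]). Breden and Chu [BC] treat even polynomial potentials.
- **High dimension.** The dimension-free rates I know of use tensorization or classical orthogonal polynomials. Bizeul and Klartag [BK] note that quantitative results are scarce. Their minimax theorem for Lipschitz regression *assumes* the Gaussian rate, with the Gaussian and the cube as examples. In the converse direction, dimension-free Markov–Bernstein inequalities are known for product measures [MB].
- **Eigenvalues.** E. Milman [Mi] compares all eigenvalues of a strongly log-concave measure with the Gaussian ones. He uses a transport map, which does not preserve polynomials.
- **The discrete cube.** Chandrasekaran, Gaitonde, Moitra and Vasilyan [CGMV] show that, under rapidly mixing spin systems, functions orthogonal to low-degree polynomials decay exponentially under noise.

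To my knowledge, no dimension-free rate tending to zero had been established for the class of strongly log-concave measures.

### New results

**Theorem 1.** *Let $f\in L^2(\mu)$ be locally Lipschitz.*

*(a) If $\mu$ is $\kappa$-log-concave with $\kappa>0$, then*
$$\kappa\sum_k k\|f_k\|^2\le\|\nabla f\|^2 .$$
*In particular, $E_m(f)^2\le\|\nabla f\|^2/(\kappa(m+1))$.*

*(b) If $V\in C^2(\mathbb R^d)$ and $0\le\nabla^2V\le\beta I$, then*
$$\|\nabla f\|^2\le\beta\sum_k k\|f_k\|^2 .$$
*In particular, $\|\nabla P\|\le\sqrt{\beta m}\,\|P\|$ for $P\in\mathcal P_m$.*

The Brascamp–Lieb inequality bounds only the first term of $\sum_mE_m(f)^2$. Part (a) bounds the whole sum with the same constant. It also verifies the hypothesis of the minimax theorem of [BK] for every isotropic $\kappa$-log-concave measure, with a constant depending only on $\kappa$.

Part (a) follows from a bound on noise stability. Let $X\sim\mu$, let $G$ be an independent standard Gaussian vector, and set
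$$S_s(f)=\mathbb E\,\big|\mathbb E[f(X)\mid X+\sqrt s\,G]\big|^2 .$$

**Theorem 2.** *If $\mu$ is $\kappa$-log-concave with $\kappa>0$, then for all $f\in L^2(\mu)$ and $s>0$,*
$$S_s(f)\le\sum_k(1+\kappa s)^{-k}\|f_k\|^2 .$$

For the Gaussian with $\nabla^2V=\kappa I=\beta I$, the three displayed inequalities of Theorems 1 and 2 are equalities for every $f$.

**Theorem 3.** *Let $2\le q\le\infty$, and suppose that $V-|x|^q/q$ is convex. For $q=\infty$ this means that $\mu$ is supported in the unit ball. Then for locally Lipschitz $f\in L^2(\mu)$,*
$$\sum_k k^{2-2/q}\|f_k\|^2\le C\|\nabla f\|^2 .$$

The exponent is optimal already for $d=1$. By scaling, every log-concave measure on a convex body $K$ satisfies
$$E_m(f)\le \frac{C\operatorname{diam}(K)}{m+1}\,\|\nabla f\| .$$
Up to the constant, this extends the Payne–Weinberger inequality to all degrees.

For a Borel set $A$, let $\mu^+(A)=\liminf_{r\downarrow0}\mu(A_r\setminus A)/r$, where $A_r$ is the $r$-neighbourhood of $A$. Let $\deg_\varepsilon(A)$ be the least degree of a polynomial within $\varepsilon$ of $1_A$ in $L^1(\mu)$.

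**Corollary 4.** *Let $\mu$ be $\kappa$-log-concave with $\kappa>0$, and let $0<\varepsilon<1/2$. Then*
$$\deg_\varepsilon(A)\le C\big(1+\mu^+(A)^2/\kappa\big)\,\varepsilon^{-2}\log(1/\varepsilon).$$
*If also $V\in C^2(\mathbb R^d)$ and $\nabla^2V\le\beta I$, then $\deg_\varepsilon(A)$ is at most:*

1. *$C(\beta/\kappa)(\log k)\,\varepsilon^{-2}\log(1/\varepsilon)$, if $A$ is an intersection of $k\ge2$ halfspaces;*
2. *$C(\beta/\kappa)\sqrt d\,\varepsilon^{-2}\log(1/\varepsilon)$, if $A$ is convex;*
3. *$(\beta/\kappa)(C\ell/\varepsilon)^{2\ell+2}$, if $A=\{P>0\}$ with $\deg P=\ell\ge1$.*

By $L^1$ polynomial regression [KKMS], a degree bound $m$ gives agnostic learning with excess error $O(\varepsilon)$ in time $\mathrm{poly}((d+1)^m,1/\varepsilon)$, without knowledge of $\mu$. The first bound of the corollary matches the Gaussian bound of [PSW], which improved [KOS]. For intersections of $k$ halfspaces under our class of measures, the previous degree bounds I know of are at least polynomial in $k$ [KKM, KSV].

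Some assumption beyond log-concavity is necessary. For the two-sided exponential law, no bound $E_m(f)\le o(1)\|\nabla f\|$ holds uniformly in $f$ (see [BK]). I do not know whether subgaussian tails suffice.

### Method and credit

The starting point is the idea of Breden and Chu [BC]. For a non-classical weight on the line, the operator $-\partial^2+V'\partial$ is not diagonal in orthogonal polynomials. They observe that it still has a Cholesky factorization $D^*D$ and, in a second basis, a reverse Cholesky factorization $DD^*$, with the same triangular $D$. Approximation rates can then be read from the triangular factor.

They estimate the entries of $D$ through Painlevé-type recurrences. In $\mathbb R^d$ the entries are out of reach, but triangularity and a comparison of the two products turn out to be enough. Section 3 applies this directly to $D=\nabla$. For the lower bound, $\nabla$ is not onto when $d\ge2$, so Section 4 uses the heat operator as the triangular factor.

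The derivative formulas in Lemma 5 are due to Klartag and Putterman [KP]. The use of noise processes to control functions orthogonal to low degrees appears in [CGMV], who also point to [KP]. A comparison of $DD^*$ with $D^*D$ on tensor fields is central to [BaK]. Our maximum principle argument, which controls the cross terms between different degrees, is in the spirit of complex interpolation and of Berndtsson and Lempert [BeL].

## 2. Preliminaries

We use three published inequalities.

- **[BL]** If $\nu$ is $a$-log-concave with $a>0$, then $\operatorname{Var}_\nu f\le a^{-1}\int|\nabla f|^2d\nu$ for locally Lipschitz $f\in L^2(\nu)$. In particular, $\operatorname{Cov}\nu\le a^{-1}I$.
- **[BLe]** For the same $\nu$, $\nu^+(A)\ge\sqrt{2a/\pi}\,\min(\nu(A),1-\nu(A))$.
- **[CW]** If $\nu$ is log-concave, $\deg P\le\ell$ and $\|P\|_{L^2(\nu)}=1$, then $\nu(|P|\le t)\le C\ell\,t^{1/\ell}$.

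The last two are needed only for Corollary 4.

Write $Nf=\sum_k kf_k$, and let $\Pi_{\ge j}$ be the orthogonal projection onto $\mathcal P_{j-1}^\perp$, with $\mathcal P_{-1}=\{0\}$. Both act on vector fields coordinatewise.

**The commutator identity.** Suppose $V\in C^2(\mathbb R^d)$ has bounded Hessian. The adjoint of $\nabla$ is $\nabla^*h=\nabla V\cdot h-\operatorname{div}h$. Since $[\partial_i,\partial_j^*]=\partial_{ij}V$, integration by parts gives
$$\|\nabla^*h\|^2=\int\Big(\sum_{i,j}\partial_ih_j\,\partial_jh_i+\nabla^2V(h,h)\Big)d\mu. \tag{1}$$
This holds for smooth fields whose derivatives grow polynomially. By mollification, it also holds for $C^1$ fields with bounded derivative.

**Truncation.** Let $\mu^R$ be $\mu$ conditioned on the centred ball of radius $R$. Conditioning preserves the hypotheses of Theorems 2 and 3.

The squared norm of the projection of $f$ onto $\mathcal P_m$ is $b^TM^{-1}b$, where $M$ is the Gram matrix of the monomials and $b$ lists their inner products with $f$. Therefore, for each fixed $f\in L^2(\mu)$ and $k$, the quantity $\|f_k\|^2$ computed for $\mu^R$ converges to the one for $\mu$ as $R\to\infty$.

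## 3. Proof of Theorem 1(b)

We prove the inequality on $\mathcal P_m$ by induction. The case $m=0$ is trivial.

Let $D=\nabla:\mathcal P_m\to(\mathcal P_{m-1})^d$. For $h\in(\mathcal P_{m-1})^d$, the function $D^*h$ is the projection of $\nabla^*h$ onto $\mathcal P_m$. By (1), and the induction hypothesis for each coordinate of $h$,
$$\|D^*h\|^2\le\sum_i\|\nabla h_i\|^2+\beta\|h\|^2\le\beta\langle(N+1)h,h\rangle .$$
This bounds the reverse product: $DD^*\le\beta(N+1)$. Equivalently,
$$B=(\beta(N+1))^{-1/2}D$$
is a contraction.

Triangularity now transfers the bound to $D^*D$. The operator $B$ maps $\mathcal P_j$ into $(\mathcal P_{j-1})^d$, so $\Pi_{\ge j}B=\Pi_{\ge j}B\,\Pi_{\ge j+1}$. Since $N+1=\sum_{j\ge0}\Pi_{\ge j}$,
$$\|Df\|^2=\beta\sum_{j\ge0}\|\Pi_{\ge j}Bf\|^2\le\beta\sum_{j\ge0}\|\Pi_{\ge j+1}f\|^2=\beta\langle Nf,f\rangle .$$
This completes the induction.

For general $f$ we may assume $\sum_k k\|f_k\|^2<\infty$. By the polynomial case, the gradients of the partial sums of $\sum_k f_k$ are Cauchy in $L^2(\mu)$. Their limit is $\nabla f$, because the density is locally bounded below. The inequality passes to the limit. ∎

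## 4. Proofs of Theorems 2 and 1(a)

Let $\gamma_s$ be the centred Gaussian density with covariance $sI$. The vector $Y_s=X+\sqrt s\,G$ has density $\varrho_s=\mu*\gamma_s=e^{-V_s}$. Write $\langle\cdot,\cdot\rangle_s$ and $\|\cdot\|_s$ for the inner product and norm of $L^2(\varrho_s)$, and put $L_s=-\Delta+\nabla V_s\cdot\nabla$.

The heat operator $H_sh=h*\gamma_s$ is a contraction from $L^2(\varrho_s)$ to $L^2(\mu)$. It preserves every $\mathcal P_m$, so it is upper triangular with respect to degree. Its adjoint is
$$Q_sf(y)=\mathbb E[f(X)\mid Y_s=y]=\frac{((f\mu)*\gamma_s)(y)}{\varrho_s(y)} .$$
Thus $S_s(f,h)=\langle Q_sf,Q_sh\rangle_s$ is the form of the reverse Cholesky product $H_sH_s^*$.

If $\mu$ is $\kappa$-log-concave with $\kappa\ge0$, the law of $X$ given $Y_s$ is $(\kappa+1/s)$-log-concave. Applying [BL] to this law gives
$$0\le\|f\|^2-S_s(f)=\mathbb E\operatorname{Var}(f(X)\mid Y_s)\le s\|\nabla f\|^2 \tag{2}$$
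for locally Lipschitz $f\in L^2(\mu)$. It also gives
$$\nabla^2V_s=\frac Is-\frac{\operatorname{Cov}(X\mid Y_s=\cdot)}{s^2}\ \ge\ \kappa_sI,\qquad \kappa_s:=\frac{\kappa}{1+\kappa s}. \tag{3}$$

**Lemma 5.** *Let $\mu$ be compactly supported and $\kappa$-log-concave with $\kappa\ge0$, and let $f,h$ be bounded on its support. With primes denoting derivatives in $s>0$,*
$$S_s'(f,h)=-\langle L_sQ_sf,Q_sh\rangle_s,\qquad S_s''(f)+\kappa_sS_s'(f)\ge\|L_sQ_sf\|_s^2 .$$
*Moreover, $s\mapsto S_s(f)$ is nonincreasing, convex and log-convex.*

*Proof.* Put $g=Q_sf$. By compactness of the support, all derivatives of $g$ and $V_s$ grow at most polynomially in $y$, and $\varrho_s$ has Gaussian decay, locally uniformly in $s$. This justifies the differentiations and integrations by parts below.

Let $\Box=\partial_s-\frac12\Delta+\nabla V_s\cdot\nabla$. Both $\varrho_s$ and $g\varrho_s$ solve the heat equation $\partial_s=\frac12\Delta$. Hence $\Box g=0$, and $\frac d{ds}\int u\varrho_s=\int(\Box u)\varrho_s$ for functions $u$ with the growth just described. The chain rule gives
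$$\Box g^2=-|\nabla g|^2,\qquad \Box|\nabla g|^2=-|\nabla^2g|_{HS}^2-2\nabla^2V_s(\nabla g,\nabla g).$$
Therefore $S_s'(f)=-\|\nabla g\|_s^2=-\langle L_sg,g\rangle_s$, and polarization proves the first formula.

Next apply (1) to the measure $\varrho_s$ and the field $\nabla g$:
$$S_s''(f)=\int\big(|\nabla^2g|_{HS}^2+2\nabla^2V_s(\nabla g,\nabla g)\big)\varrho_s=\|L_sg\|_s^2+\int\nabla^2V_s(\nabla g,\nabla g)\,\varrho_s .$$
By (3), the last integral is at least $-\kappa_sS_s'(f)\ge0$. Finally, Cauchy–Schwarz gives $S_s'(f)^2\le\|g\|_s^2\|L_sg\|_s^2\le S_s(f)S_s''(f)$. ∎

The next lemma is the quantitative form of triangularity. Its constant depends on the dimension, but will disappear from the final bound.

**Lemma 6.** *If $\mu$ is supported in the centred ball of radius $R$ and $f\perp\mathcal P_{k-1}$, then $S_s(f)=O(s^{-k})$ as $s\to\infty$.*

*Proof.* Set
$$I_f(r,\xi)=\int f(x)\,e^{r\,x\cdot\xi-r^2|x|^2/2}\,d\mu(x).$$
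With $r=s^{-1/2}$, the substitution $y=\sqrt s\,\xi$ gives
$$S_s(f)=\int\frac{|I_f(r,\xi)|^2}{I_1(r,\xi)}\,\gamma_1(\xi)\,d\xi .$$
The coefficient of $r^j$ in the exponential belongs to $\mathcal P_j$ as a function of $x$. So the entire function $r\mapsto I_f(r,\xi)$ vanishes to order at least $k$ at zero.

For $0<r\le1$, the Schwarz lemma gives
$$|I_f(r,\xi)|\le r^k\|f\|\,e^{R|\xi|+R^2/2}.$$
Also $I_1(r,\xi)\ge e^{-R|\xi|-R^2/2}$. Since $e^{3R|\xi|}\gamma_1(\xi)$ is integrable, the lemma follows. ∎

**Proof of Theorem 2.** First let $\mu$ be compactly supported and let $f$ be a polynomial. Extend all forms to Hermitian forms on complex functions. Lemma 5 remains valid, by separating real and imaginary parts.

Use the time $t=\log(1+\kappa s)$, and denote derivatives in $t$ by dots. Then $\dot s=\ddot s=1/\kappa_s$. With $A_s=\kappa_s^{-1}L_sQ_s$, Lemma 5 becomes
$$\dot S(f,h)=-\langle A_sf,Q_sh\rangle_s,\qquad \ddot S(f)\ge\|A_sf\|_s^2. \tag{4}$$

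For $z=t+i\vartheta$ with $t>0$, define
$$F(z)=\sum_ke^{kz/2}f_k,\qquad u(z)=S_{s(t)}(F(z)).$$
The sum is finite and holomorphic in $z$. Writing $F_z=dF/dz$, we have
$$\partial_t^2u=\ddot S(F)+4\operatorname{Re}\dot S(F,F_z)+2S(F_z)+2\operatorname{Re}S(F,F_{zz}),$$
$$\partial_\vartheta^2u=2S(F_z)-2\operatorname{Re}S(F,F_{zz}).$$
Adding these and using (4),
$$(\partial_t^2+\partial_\vartheta^2)u\ \ge\ \|A_sF-2Q_sF_z\|_s^2\ \ge\ 0 .$$
So $u$ is subharmonic in the right half-plane.

By Lemma 6,
$$u(z)^{1/2}\le\sum_k(1+\kappa s)^{k/2}S_s(f_k)^{1/2}$$
stays bounded as $t\to\infty$, uniformly in $\vartheta$. We also have
$$u(z)\le\|F(z)\|^2=\sum_ke^{kt}\|f_k\|^2,$$
and the right side tends to $\|f\|^2$ as $t\downarrow0$.

Thus $u$ is a bounded subharmonic function whose boundary upper limits are at most $\|f\|^2$. The Phragmén–Lindelöf principle gives $u\le\|f\|^2$ throughout the half-plane. At $\vartheta=0$ this reads
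$$S_s\big((1+\kappa s)^{N/2}f\big)\le\|f\|^2 .$$
For fixed $s$, replace $f$ by $(1+\kappa s)^{-N/2}f$. This proves the theorem for compact support and polynomial $f$.

For general $\mu$ and polynomial $f$, apply this to $\mu^R$. The right side converges by Section 2. On the left, the integrand $|(f\mu^R)*\gamma_s|^2/(\mu^R*\gamma_s)$ converges pointwise, so Fatou's lemma applies. Finally, both sides of the theorem are bounded quadratic forms on $L^2(\mu)$, and polynomials are dense. ∎

**Proof of Theorem 1(a).** By Theorem 2 and (2),
$$\sum_k\frac{1-(1+\kappa s)^{-k}}{s}\,\|f_k\|^2\le\frac{\|f\|^2-S_s(f)}s\le\|\nabla f\|^2 .$$
Let $s\downarrow0$ and use Fatou's lemma. ∎

## 5. Proof of Theorem 3

By truncation and Fatou's lemma, we may assume that $\mu$ has compact support. Put $\theta=2-2/q\in[1,2]$.

**Step 1: adding curvature.** For each integer $k\ge1$, there is a function $U$ such that:

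- its oscillation on the support of $\mu$ is at most $k/2$;
- the measure $\tilde\mu\propto e^{-U}\mu$ is $k^{\theta-1}$-log-concave.

If $q=\infty$, take $U=k|x|^2/2$. Otherwise let $a=k^{1/q}$, and take $U$ radial with radial derivative $(a^{q-2}r-r^{q-1})_+$. Its oscillation is at most $a^q/2=k/2$. The function
$$|x|^q/q+U-a^{q-2}|x|^2/2$$
has radial derivative $(r^{q-1}-a^{q-2}r)_+$. This is nonnegative and nondecreasing, so the function is convex. Since $a^{q-2}=k^{\theta-1}$, the claim follows.

Taking $k=1$ and comparing densities in [BL], as in the Holley–Stroock argument, gives
$$\operatorname{Var}_\mu f\le e^{1/2}\|\nabla f\|^2. \tag{5}$$

**Step 2: decay of high degrees.** We claim that for $k\ge4$ and every polynomial $\phi\perp\mathcal P_{k-1}$,
$$S_s(\phi)^{1/2}\le\frac{\|\phi\|}{1+k^\theta s/8}. \tag{6}$$

Normalize $\|\phi\|=1$, and write $\tilde\mu=w\mu$. On the support, $\sup w/\inf w\le e^{k/2}$. The function $\phi/w$ is orthogonal to $\mathcal P_{k-1}$ in $L^2(\tilde\mu)$, and $(\phi/w)\tilde\mu=\phi\mu$. Put $x=k^{\theta-1}s$. Theorem 2 for $\tilde\mu$ gives
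$$S_s(\phi)\le(\sup w)\int\frac{|(\phi\mu)*\gamma_s|^2}{\tilde\mu*\gamma_s}\le(\sup w)(1+x)^{-k}\int\frac{\phi^2}{w}\,d\mu\le e^{k/2}(1+x)^{-k}.$$

For $x\ge2$, this is at most $(1+x)^{-k/2}\le(1+kx/4)^{-2}$. For $x\le2$, log-convexity between $x=0$ and $x=2$ gives
$$S_s(\phi)\le3^{-kx/4}\le(1+kx/8)^{-2}.$$
This proves (6).

**Step 3: duality.** If $\phi$ is a polynomial with $\int_0^\infty S_s(\phi)\,ds<\infty$, then
$$\langle f,\phi\rangle^2\le2\|\nabla f\|^2\int_0^\infty S_s(\phi)\,ds. \tag{7}$$

To see this, recall that a nonnegative, nonincreasing, convex $C^2$ function $v$ satisfies
$$v(s)-v(\infty)=\int_s^\infty(r-s)v''(r)\,dr.$$
Apply this to $S_s(f)$, $S_s(\phi)$ and $S_s(f\pm\phi)$. Using (2) at $s=0$ and $S_s(\phi)\to0$ at infinity, we obtain
$$\int_0^\infty S_s''(f)\,ds\le\|\nabla f\|^2,\qquad \int_0^\infty s^2S_s''(\phi)\,ds=2\int_0^\infty S_s(\phi)\,ds,$$
$$\langle f,\phi\rangle=\int_0^\infty s\,S_s''(f,\phi)\,ds .$$
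The form $S_s''$ is positive semidefinite by Lemma 5. Cauchy–Schwarz now gives (7).

**Step 4: summation.** Let $\lambda_j=2^{j\theta}$ and $g_j=\sum_{2^j\le k<2^{j+1}}f_k$. Put
$$b_j=\lambda_j^{1/2}\|g_j\|,\qquad \phi=\sum_{j=2}^J\lambda_jg_j .$$
Then $\langle f,\phi\rangle=\sum_{j=2}^Jb_j^2$. By (6) and the triangle inequality for $S_s^{1/2}$,
$$\int_0^\infty S_s(\phi)\,ds\le\sum_{i,j=2}^Jb_ib_j\int_0^\infty\frac{\sqrt{\lambda_i\lambda_j}\;ds}{(1+\lambda_is/8)(1+\lambda_js/8)}=8\sum_{i,j=2}^Jb_ib_j\frac{\tau_{ij}}{\sinh\tau_{ij}} .$$
Here $\tau_{ij}=\frac12|i-j|\,\theta\log2$, and the ratio is $1$ on the diagonal.

Since $\theta\ge1$, this symmetric kernel has row sums bounded by an absolute constant. The right side is therefore at most $C\sum_{j=2}^Jb_j^2$. By (7),
$$\sum_{j=2}^Jb_j^2\le C\|\nabla f\|^2.$$
Letting $J\to\infty$ controls all degrees $k\ge4$. Inequality (5) controls $k=1,2,3$. ∎

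## 6. Proof of Corollary 4

**The general bound.** As in the Gaussian argument of [PSW], we smooth and then truncate. Let $\Gamma=\mu^+(A)<\infty$, $p=Q_s1_A$ and $h=H_sp$. Since $0\le h\le1$,
$$\|1_A-h\|_{L^1(\mu)}=2\,\mathbb E\big[p(Y_s)(1-p(Y_s))\big].$$
The conditional laws of $X$ given $Y_s$ are $(1/s)$-log-concave and average to $\mu$. By Fatou's lemma, their boundary measures of $A$ average to at most $\Gamma$. So [BLe] gives
$$\|1_A-h\|_{L^1(\mu)}\le\sqrt{2\pi s}\,\Gamma .$$
Theorem 2 gives
$$E_m(h)\le\|Q_s\Pi_{\ge m+1}\|_{\rm op}\,\|p\|_s\le(1+\kappa s)^{-(m+1)/2}.$$
Take $s=\varepsilon^2/(8\pi(\Gamma^2+\kappa))$. Both errors are then at most $\varepsilon/2$ for $m$ of the stated size.

**Items 1 and 2.** We adapt the Gaussian surface area arguments of Ball [Ba] and Nazarov (see [KOS]). We may assume that $A$ is convex with nonempty interior. With $\varrho=e^{-V}$, we have $\Gamma=\int_{\partial A}\varrho$.

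Let $n$ be the outer unit normal and put $a(y)=\nabla V(y)\cdot n$. Since $\nabla^2V\le\beta I$,
$$\varrho(y+tn)\ge\varrho(y)\,e^{-ta(y)-\beta t^2/2}\qquad(t\in\mathbb R). \tag{8}$$
Outer normal rays of a convex set are disjoint, and the normal map has Jacobian at least one. Hence
$$\int_{\partial A}\psi(a)\,\varrho\le1,\qquad\text{where}\quad \psi(a)=\int_0^\infty e^{-ta-\beta t^2/2}\,dt. \tag{9}$$
The function $\psi$ is decreasing and convex. For $a\ge0$ it satisfies $\psi(a)\ge1/(e(a+\sqrt\beta))$.

*Intersections of halfspaces.* For each of the $k$ bounding hyperplanes $H$, integrating (8) over $H\times\mathbb R$ gives
$$\int_He^{a^2/(2\beta)}\varrho\le\sqrt{\beta/(2\pi)}.$$
Let $a_0=\sqrt{2\beta\log k}$. The part of $\partial A$ where $a>a_0$ therefore contributes at most $\sqrt\beta$ to $\Gamma$. By (9), the rest contributes at most $1/\psi(a_0)$. Thus $\Gamma\le C\sqrt{\beta\log k}$.

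*General convex sets.* We have $\|\nabla V\|^2=\int\Delta V\,d\mu\le\beta d$, so (1) gives $\|\nabla^*\nabla V\|^2\le2\beta^2d$. By the divergence theorem,
$$\int_{\partial A}a\varrho=-\int_A\nabla^*\nabla V\,d\mu\le\beta\sqrt{2d}.$$
If $\Gamma>0$, Jensen's inequality in (9) yields $\Gamma\,\psi(\beta\sqrt{2d}/\Gamma)\le1$. Hence $\Gamma\le e(\beta\sqrt{2d}/\Gamma+\sqrt\beta)$, and so $\Gamma\le C\sqrt\beta\,d^{1/4}$.

Substituting these two estimates in the general bound proves items 1 and 2.

**Item 3.** Normalize $\|P\|=1$, and let $h=\min(1,P_+/t)$. By [CW], the choice $t=(\varepsilon/(2C\ell))^\ell$ gives $\|1_A-h\|_{L^1(\mu)}\le\varepsilon/2$. The two parts of Theorem 1 give
$$E_m(h)^2\le\frac{\|\nabla P\|^2}{\kappa(m+1)t^2}\le\frac{\beta\ell}{\kappa(m+1)t^2}.$$
This is at most $\varepsilon^2/4$ for $m$ of the stated size. ∎
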